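\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\ts}{\theta^*}
\newcommand{\tht}{\widehat\theta}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\se}{\mathrm{se}_n}
\newcommand{\pto}{\stackrel{p}{\longrightarrow}}
\newcommand{\dto}{\stackrel{d}{\longrightarrow}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\setlist[enumerate]{label=(\alph*),itemsep=2pt}

\title{Optimal inference in adaptive linear regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choosing covariates adaptively makes estimation in the linear model harder by a logarithmic factor. We determine this factor exactly. For $n$ covariates in the unit ball of $\R^d$ with Gram matrix $S_n\succeq I$, the minimax risk in the norm of $S_n$ is asymptotic to $\sigma^2\frac{d-1}{4}\log(n/d)$ whenever $d\ge2$ and $n/d\to\infty$, and to $2\sigma^2\log\log n$ when $d=1$. The same constants govern confidence intervals for linear functionals. For $d\ge2$, least squares is suboptimal by a factor of four, and the optimum is attained by recursive least squares with about half the usual gain. This recursion also yields an asymptotically Gaussian pivot with no stability or exploration condition. Its variance is inflated by $O(\log n)$, which is the optimal order for $d\ge 2$ and improves on the factor $\log n\cdot\log\log n$ of online debiasing. The improvement requires a rotated square root of $S_n$: we prove that it is impossible with the symmetric one.
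\end{abstract}

\section{Introduction}

We study the adaptive linear regression model
\begin{equation}\label{eq:model}
y_i=\langle x_i,\ts\rangle+\epsilon_i,\qquad i=1,\dots,n,
\end{equation}
where $\ts\in\R^d$ is unknown. The data are adapted to a filtration $\{\F_i\}$, the covariate $x_i$ is $\F_{i-1}$-measurable, and the errors are martingale differences with conditional variance $\sigma^2$. Bandit algorithms, active learning and autoregressions all produce data of this form. Write $S_n=\sum_{i\le n}x_ix_i^\top$. The least squares estimator $\tht_{\rm LS}$ is asymptotically normal if $S_n$ is asymptotically deterministic, and can fail to be so otherwise \cite{LW}.

Khamaru, Deshpande, Lattimore, Mackey and Wainwright \cite{KDLMW} constructed an online debiased estimator satisfying
\begin{equation}\label{eq:old}
\sqrt{\gamma_n/\sigma^2}\;S_n^{1/2}(\tht-\ts)\dto\Nor(0,I).
\end{equation}
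Their Theorem 1 assumes a growth condition on $S_n$ and three further conditions that couple the design to the debiasing weights. They verify these conditions for multi-armed bandits, scalar autoregression and designs with forced exploration, each time with $1/\gamma_n=\log n\cdot\log\log n$. Their Theorem 2 gives a minimax lower bound of order $d\log n$ for $n\gtrsim d^3$. It remained open whether the design conditions are needed, how large $\gamma_n$ can be, and what the minimax risk is.

\subsection*{Contributions}

Call a design \emph{standard} if $\max_i\|x_i\|\le1$ and $S_n\succeq I$ almost surely. This fixes the scale and places no other restriction on the adaptivity. Put
\begin{equation}\label{eq:kappa}
N=\log(n/d),\qquad
\kappa_{n,d}=\begin{cases}\frac{d-1}{4}\,N,& d\ge2,\\ 2\log\log n,& d=1.\end{cases}
\end{equation}
We prove three results.
\begin{enumerate}[label=(\roman*)]
\item For every standard design, \eqref{eq:old} holds with $1/\gamma_n\le(\frac32+o(1))\log n$ once $S_n^{1/2}$ is multiplied by an observable orthogonal matrix (Theorem~\ref{thm:normal} and Proposition~\ref{prop:dimfree}). For $d\ge2$, no procedure achieves $1/\gamma_n\le(\frac18-\varepsilon)\log n$.
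\item Without the rotation, \eqref{eq:old} is achievable uniformly over standard designs if and only if $\gamma_n\kappa_{n,d}\to0$ (Theorem~\ref{thm:lower}).
\item The minimax risk is $(1+o(1))\sigma^2\kappa_{n,d}$ in the whole range $n/d\to\infty$, both for $\ts$ and for a single coordinate (Corollary~\ref{cor:minimax}). For $d\ge2$, one estimator attains it, needs only $2+\Delta$ moments, and adapts optimally to the spectrum of $S_n$.
\end{enumerate}

\subsection*{Related work}

Online debiasing originates with Deshpande et al.~\cite{DMST}. The work closest to our Gaussian pivot is that of Ying, Khamaru and Zhang \cite{YKZ}, who introduced estimating equations with predictable weights. Our estimator \eqref{eq:sr} belongs to their class, and in one dimension our weights resemble theirs. For general designs, their limit theorem is normalized by a weighted cross-product matrix. Our weights make that matrix an approximate square root of $S_n$. Other approaches exploit partial adaptivity \cite{LYGKZ}, directional stability \cite{Shen}, or a known sampling policy \cite{Leiner}.

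A second line of work uses self-normalized concentration. Abbasi-Yadkori, P\'al and Szepesv\'ari \cite{APS} bound the squared error of ridge regression by a log-determinant with coefficient one. Whitehouse, Wu and Ramdas \cite{WWR} give bounds in terms of the condition number and an iterated logarithm, and Chen et al.~\cite{CQRZ} show that no nontrivial scale-invariant bound exists for $d\ge2$. Confidence sets built from online learning algorithms appear in \cite{CFKN,ZXZS}, and kernel regression is treated in \cite{Lat,HS}. To our knowledge, neither the coefficient $1/4$ nor its optimality has been established before.

Our lower bound for $d\ge2$ refines the construction of Lattimore \cite{Lat}, discretized in \cite{KDLMW}, in which a covariate is chosen so that two priors make the same predictions. We use geometrically growing covariates to obtain the constant, and we pair coordinates to remove the condition $n\gtrsim d^3$. That an iterated logarithm is unavoidable in scalar problems is known; see \cite{KDLMW,VW}.

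The rank-one update below is the information form of Potter's square-root filter \cite{Potter}, and the associated reduced gain is familiar in ensemble filtering \cite{WH}. The value $1/2$ is also the classical critical gain in stochastic approximation.

\subsection*{Notation}

We write $\|v\|_M^2=v^\top Mv$, $e_j$ for the standard basis vectors, and $M_+$ for the positive part of a symmetric matrix or a scalar. For $S\succ0$ with eigenvalues $\lambda_1(S)\ge\dots\ge\lambda_d(S)$, let
\[
\Phi(S)=\sum_{j=1}^d\log\frac{\lambda_j(S)}{\lmin(S)} .
\]
Standard designs satisfy $\Phi(S_n)\le(d-1)N+1$, by the arithmetic--geometric mean inequality applied to the $d-1$ largest eigenvalues. In limit statements the design and $\ts$ may depend on $n$, so the conclusions are uniform in both.

\section{From least squares to reduced gain}

We first construct predictable weights that accumulate to a square root of the Gram matrix. We then embed the resulting estimator in a family that also contains least squares.

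\subsection{Square-root weights}

Fix $\lambda>0$ and let
\[
V_i=\lambda I+S_i,\qquad q_i=x_i^\top V_{i-1}^{-1}x_i,\qquad L_i=\log\det(V_i/\lambda)=\sum_{j\le i}\log(1+q_j).
\]
Starting from $R_0=\sqrt\lambda\,I$, define
\begin{equation}\label{eq:w}
w_i=\frac{R_{i-1}^{-\top}x_i}{1+\sqrt{1+q_i}},\qquad R_i=R_{i-1}+w_ix_i^\top,\qquad \Lambda_i=\sum_{j\le i}w_jw_j^\top .
\end{equation}
Each $w_i$ is $\F_{i-1}$-measurable. We claim that
\begin{equation}\label{eq:root}
R_i^\top R_i=V_i,\qquad \|w_i\|^2=\tanh\big(\tfrac14\log(1+q_i)\big)\le1,\qquad \operatorname{tr}\Lambda_n\le\tfrac14L_n .
\end{equation}
Indeed, $c=1+\sqrt{1+q_i}$ satisfies $c^2=2c+q_i$. By induction $\|w_i\|^2=q_i/c^2=(c-2)/c$, and $R_i^\top R_i-V_{i-1}=(2/c+q_i/c^2)x_ix_i^\top=x_ix_i^\top$.

The matrix $A_n=\sum_iw_ix_i^\top=R_n-R_0$ is invertible when $S_n\succ0$, because then $\|R_nv\|>\|R_0v\|$ for $v\ne0$. The \emph{square-root estimator} is
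\begin{equation}\label{eq:sr}
\tht_{\rm SR}=A_n^{-1}\sum_{i=1}^nw_iy_i,\qquad\text{so that}\qquad A_n(\tht_{\rm SR}-\ts)=\sum_{i=1}^nw_i\epsilon_i .
\end{equation}
The normalized error is thus exactly a martingale, with total conditional variance at most $\sigma^2L_n/4$.

\subsection{Recursive least squares with reduced gain}

For $\beta\in[\frac12,1]$ and a starting point $\theta$, set $m_0(\theta)=\theta$ and
\begin{equation}\label{eq:rec}
m_i(\theta)=m_{i-1}(\theta)+k_i\big(y_i-\langle x_i,m_{i-1}(\theta)\rangle\big),\qquad
k_i=\frac{1-(1+q_i)^{-\beta}}{q_i}\,V_{i-1}^{-1}x_i .
\end{equation}
Rounds with $x_i=0$ are skipped, here and in all sums below. When $S_n\succ0$, the affine map $m_n$ has a unique fixed point $\tht_{\beta,\lambda}$ (Section~\ref{sec:pf2}). For $\beta=1$ the fixed point is $\tht_{\rm LS}$. For $\beta=\frac12$ we have $k_i=R_i^{-1}w_i$, and it is $\tht_{\rm SR}$.

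To adapt to the spectrum, we choose $\lambda$ from a grid. Given $\eta\in(0,\frac12]$ and $h>0$, let
\begin{equation}\label{eq:grid}
\widehat\jmath=\big\lfloor h^{-1}\log\lmin(S_n)\big\rfloor,\qquad \widehat\lambda=\eta^2e^{h\widehat\jmath},\qquad \tht_\beta=\tht_{\beta,\widehat\lambda}.
\end{equation}

\section{Main results}

Section~\ref{sec:normal} treats Gaussian pivots, Section~\ref{sec:conf} gives sharp error bounds and confidence sets, and Section~\ref{sec:lower} gives the matching lower bounds.

\subsection{Asymptotic normality guarantees}\label{sec:normal}

\subsubsection*{Assumptions}
\begin{itemize}
\item[(A)] There are constants $\Delta\in(0,1]$ and $K$ such that $\E[\epsilon_i\mid\F_{i-1}]=0$, $\E[\epsilon_i^2\mid\F_{i-1}]=\sigma^2$ and $\E[|\epsilon_i/\sigma|^{2+\Delta}\mid\F_{i-1}]\le K$.
\item[(B)] The non-random sequences $\lambda_n>0$ and $g_n\to\infty$ satisfy $\lambda_n/\lmin(S_n)\pto0$ and $\P(\Lambda_n\preceq g_nI)\to1$, where the weights use $\lambda=\lambda_n$.
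\end{itemize}
Condition (A) is the moment condition of \cite{KDLMW}, with a non-random bound. By \eqref{eq:root}, the second half of (B) holds if $\P(L_n\le4g_n)\to1$. So (B) asks only for a range that contains the eigenvalues of $S_n$. The number $g_n$ plays the role of $1/\gamma_n$.

Given $Z\sim\Nor(0,I)$ independent of $\F_n$ and an estimator $\widehat\sigma$, we complete the variance in \eqref{eq:sr}:
\[
\tht_{\rm G}=\tht_{\rm SR}+\widehat\sigma A_n^{-1}(g_nI-\Lambda_n)_+^{1/2}Z .
\]

\begin{theorem}\label{thm:normal}
Let $d$ be fixed, let (A) and (B) hold, and let $\widehat\sigma/\sigma\pto1$.
\begin{enumerate}
\item With $O_n$ the orthogonal polar factor of $A_nS_n^{-1/2}$,
\begin{equation}\label{eq:new}
(g_n\widehat\sigma^2)^{-1/2}\,O_nS_n^{1/2}(\tht_{\rm G}-\ts)\dto\Nor(0,I).
\end{equation}
\item Let $n_0=n-d\lceil g_n^2\rceil$. If $n_0\ge0$ and $L_n-L_{n_0}=o_p(g_n)$, then \eqref{eq:new} also holds for an explicit estimator and an orthogonal matrix that use no external randomness.
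\item Suppose that $\widehat\sigma=\sigma$, and that $S_n\succ0$ and $\Lambda_n\preceq g_nI$ almost surely. Let $T_n=A_n(\tht_{\rm G}-\ts)/(\sigma\sqrt{g_n})$. If the second and third derivatives of $f$ are bounded by $1$ in operator norm, then
\[
|\E f(T_n)-\E f(Z)|\le(K+2)\,d\,g_n^{-\Delta/2}.
\]
If the errors are conditionally Gaussian, then $T_n\sim\Nor(0,I)$ exactly.
\end{enumerate}
\end{theorem}
\noindent See Section~\ref{sec:pf1} for the proof.

Every standard design satisfies the design conditions of all three parts, for large $n$, with
\[
\lambda_n=1/\log n,\qquad g_n=\tfrac d4\log(1+n\log n)\sim\tfrac d4\log n .
\]
For (b), note that $L_n-L_{n_0}\le d\log(1+(n-n_0)\log n)=O(\log\log n)$.

The rotation does not affect confidence ellipsoids: the set of $\theta$ with $\|\tht_{\rm G}-\theta\|_{S_n}^2\le g_n\widehat\sigma^2\chi^2_{d,1-\alpha}$ has limiting coverage exactly $1-\alpha$. Part (c) gives, for our estimator, the kind of non-asymptotic guarantee asked for in the discussion of \cite{KDLMW}. The factor $d$ in $g_n$ can also be removed.

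\begin{proposition}\label{prop:dimfree}
Fix $d\ge4$ and let $\sigma$ be known. There are a randomized estimator and a random orthogonal matrix for which \eqref{eq:new} holds with $g_n\sim\frac{d-1}{d-3}\log n$, for all standard designs satisfying (A).
\end{proposition}
\noindent See Appendix~\ref{app:dimfree} for the proof. Using Theorem~\ref{thm:normal} for $d\le6$ and the proposition for $d\ge7$ gives $g_n\le(\frac32+o(1))\log n$ in every dimension. The estimator in the proposition is artificial, and its purpose is to settle the order of $g_n$.

\subsection{Confidence regions and intervals}\label{sec:conf}

Smaller confidence sets are possible if we do not insist on a Gaussian limit. In the next result $d$ is arbitrary.

\begin{theorem}\label{thm:upper}
\begin{enumerate}
\item Let (A) hold for a standard design with $N\ge1$. Take $\eta=\frac12N^{-\Delta/6}$, $h=\eta N$ and $\beta\in[\frac12+\eta,1]$. Then
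\[
\E\Big(\sigma^{-2}\|\tht_\beta-\ts\|_{S_n}^2-\beta^2\Phi(S_n)\Big)_+\le C\,d\,N^{1-\Delta/6},
\]
where $C$ depends only on $K$. For $\beta=\frac12+\eta$, the same bound holds with $\frac14$ in place of $\beta^2$.
\item Let the covariates be arbitrary, and suppose that $\E[e^{t\epsilon_i}\mid\F_{i-1}]\le e^{t^2\sigma^2/2}$ for all $t$. Take $h=1$, $\eta\in(0,\frac12]$ and $\beta\in(\frac12,1]$. With probability at least $1-\alpha$, for all $n$ with $S_n\succ0$,
\begin{align*}
\frac{(1-\eta)^2}{\sigma^2}\|\tht_\beta-\ts\|_{S_n}^2\le{}&\beta^2\Phi(S_n)+d\log\frac6{\eta^2}\\
&+\frac{2\beta^2}{2\beta-1}\Big\{(1+\eta)\log\big(2+|\log\lmin(S_n)|\big)+\log\frac3{\eta\alpha}\Big\}.
\end{align*}
\end{enumerate}
\end{theorem}
\noindent See Section~\ref{sec:pf2} for the proof.

Since $|\langle v,\tht_\beta-\ts\rangle|\le\|v\|_{S_n^{-1}}\|\tht_\beta-\ts\|_{S_n}$, the theorem gives confidence intervals in all directions at once. On standard designs with $n/d\to\infty$, half-width $(1+o(1))\sigma\sqrt{\kappa_{n,d}}\,\|v\|_{S_n^{-1}}$ suffices for any fixed level. For $d\ge2$ this follows from (a) and Markov's inequality. For $d=1$ and sub-Gaussian noise it follows from (b) with $\beta=1$.

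Letting $\beta$ decrease from $1$ to $\frac12$ divides the leading term by four. Lemma~\ref{lem:rec}(c) below gives the same improvement for the inequality of \cite{APS}, with a fixed regularizer.

\subsection{Minimax lower bounds}\label{sec:lower}

Here the errors are i.i.d.\ $\Nor(0,\sigma^2)$ with $\sigma$ known. A \emph{selection algorithm} chooses each $x_i$ as a function of the earlier data. We call it standard if it produces a standard design under every $\ts$. Procedures may be randomized and may depend on the algorithm. Write $\se=\sigma\|e_d\|_{S_n^{-1}}$.

\begin{theorem}\label{thm:lower}
Let $n/d\to\infty$. There is a sequence of standard selection algorithms for which (a)--(c) hold.
\begin{enumerate}
\item Every estimator $\widehat U$ satisfies $\sup_{\ts}\E\big[(\widehat U-\ts_d)^2/\se^2\big]\ge(1-o(1))\kappa_{n,d}$.
\item If an interval $\mathcal I$ covers $\ts_d$ with probability at least $1-\alpha$ under every $\ts$, then for each $\varepsilon>0$,
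\[
\sup_{\ts}\P\big(|\mathcal I|\ge(2-\varepsilon)\,\se\sqrt{\kappa_{n,d}}\big)\ge1-2\alpha-o(1).
\]
\item Let $d$ be fixed. If either \eqref{eq:old} or $\sqrt{\gamma_n}(\widehat U-\ts_d)/\se\dto\Nor(0,1)$ holds along every sequence of parameters, then $\gamma_n\kappa_{n,d}\to0$. If $\gamma_n\|\tht-\ts\|_{S_n}^2/\sigma^2\dto\chi^2_d$ along every sequence of parameters, then $\limsup\gamma_n\kappa_{n,d}\le d$.
\end{enumerate}
For fixed $d\ge2$ we also have the following.
\begin{enumerate}[resume]
\item Let $1\ge p_1\ge\dots\ge p_d\ge0$ with $p_1>p_d$. There are standard algorithms and priors under which $\log\lambda_j(S_n)/\log n\pto p_j$ for all $j$, and every $\widehat U$ has Bayes risk
\[
\E\big[(\widehat U-\ts_d)^2/\se^2\big]\ge\big(\tfrac14-o(1)\big)\sum_j(p_j-p_d)\log n .
\]
\item For some standard algorithms and $\ts=0$, we have $(\tht_{{\rm LS},d})^2/\se^2=(4+o_p(1))\kappa_{n,d}$.
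\end{enumerate}
\end{theorem}
\noindent See Section~\ref{sec:pf3} for the proof.

\begin{corollary}\label{cor:minimax}
Let $\Psi$ range over standard selection algorithms. As $n/d\to\infty$,
\[
\inf_{\tht}\sup_{\Psi,\ts}\frac{\E\|\tht-\ts\|_{S_n}^2}{\sigma^2}\;\sim\;\sup_\Psi\inf_{\widehat U}\sup_{\ts}\E\frac{(\widehat U-\ts_d)^2}{\se^2}\;\sim\;\kappa_{n,d}.
\]
For fixed $d\ge2$, the worst-case risk of least squares is asymptotic to $4\kappa_{n,d}$.
\end{corollary}
\begin{proof}
The first quantity dominates the second by Cauchy--Schwarz, and Theorem~\ref{thm:lower}(a) bounds the second from below. For $d\ge2$, the upper bound is Theorem~\ref{thm:upper}(a). For $d=1$, integrate the tail bound of Theorem~\ref{thm:upper}(b) with $\beta=1$ and let $\eta\to0$. The last claim combines Theorem~\ref{thm:upper}(a) at $\beta=1$ with Theorem~\ref{thm:lower}(e).
\end{proof}

\subsubsection*{Comments on parts (a), (b) and (d): estimation and intervals}
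The corollary shows that knowing the algorithm does not help in the worst case. By (b), the intervals of Section~\ref{sec:conf} cannot be uniformly shortened at any level above $\frac12$. By (d), the term $\frac14\Phi(S_n)$ in Theorem~\ref{thm:upper} is optimal for each polynomial profile of eigenvalues.

\subsubsection*{Comments on part (c): Gaussian limits}
The condition $\gamma_n\kappa_{n,d}\to0$ is also sufficient for both Gaussian limits in (c), for a simple reason. Least squares has loss $O_p(\kappa_{n,d})$ by Theorem~\ref{thm:upper}(b), so in $\tht_{\rm LS}+\sigma\gamma_n^{-1/2}S_n^{-1/2}Z$ the added noise dominates. This identifies all rates at which \eqref{eq:old} is possible. In particular, for $d\ge2$ the matrix $O_n$ cannot be dropped from Theorem~\ref{thm:normal}. Whatever rotation is used, the last claim of (c) forces $g_n\ge(\frac{d-1}{4d}-o(1))\log n$.

\section{Applications}

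We return to the three examples of \cite{KDLMW}, where the inflation factor was $\log n\cdot\log\log n$.

\subsection{Multi-armed bandits}
Let each $x_i$ be a basis vector, and suppose that each arm is pulled at least once. Then $R_i$ and $\Lambda_i$ are diagonal, $O_n=I$, and \eqref{eq:root} applies arm by arm. So \eqref{eq:new} holds with $\lambda_n=1/\log n$ and $g_n=\frac14\log(1+n\log n)$. The requirement of $\log^2n$ pulls per arm is not needed.

\subsection{Autoregressive time series}
Let $y_i=\ts y_{i-1}+\epsilon_i$ with $y_0=0$, $|\ts|\le1$ and i.i.d.\ errors satisfying (A). Then $\E S_n\le\sigma^2n^2$, and $n/S_n=O_p(1)$ because $\epsilon_i^2\le2y_i^2+2y_{i-1}^2$. So (B) holds with $\lambda_n=n/\log n$ and $g_n=\frac14\log n+\log\log n$, uniformly in $\ts$.

\subsection{Active learning without exploration}
Consider any rule that selects covariates in the unit ball, including a purely greedy one. Playing $e_1,\dots,e_d$ once makes the design standard, so Theorems~\ref{thm:normal} and~\ref{thm:upper} apply. No randomized exploration is required.

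\section{Proofs of the theorems}

By rescaling, we take $\sigma=1$ throughout.

\subsection{Proof of Theorem~\ref{thm:normal}}\label{sec:pf1}

We use Lindeberg's method, in the standard form for martingales whose variance is completed to a constant. The lemma is proved in Appendix~\ref{app:clt}.

\begin{lemma}\label{lem:clt}
Let (A) hold, and let $v_i$ be predictable vectors with $\|v_i\|\le\bar v$ and $\sum_iv_iv_i^\top\preceq I$. Put $T=\sum_iv_i\epsilon_i+(I-\sum_iv_iv_i^\top)^{1/2}Z$. For $f$ as in Theorem~\ref{thm:normal}(c), we have $|\E f(T)-\E f(Z)|\le(K+2)d\,\bar v^\Delta$. For conditionally Gaussian errors, $T\sim\Nor(0,I)$.
\end{lemma}

\paragraph{Parts (a) and (c).} Apply the lemma with $v_i=g_n^{-1/2}w_i\mathbf 1\{\Lambda_i\preceq g_nI\}$ and $\bar v=g_n^{-1/2}$. In view of \eqref{eq:sr}, this proves (c). Under the hypotheses of (a), the truncation is inactive with probability tending to one, and replacing $1$ by $\widehat\sigma$ changes $T$ by $o_p(1)$. Hence $g_n^{-1/2}A_n(\tht_{\rm G}-\ts)\dto\Nor(0,I)$.

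The matrix $R_nS_n^{-1/2}$ has Gram matrix $I+\lambda_nS_n^{-1}\pto I$, and $R_0S_n^{-1/2}\pto0$. So all singular values of $A_nS_n^{-1/2}$ tend to one. Therefore $O_nS_n^{1/2}=(I+o_p(1))A_n$, which proves (a).

\paragraph{Part (b).} We let the last observations supply the missing variance. Put $\Gamma=(g_nI-\Lambda_{n_0})_+^{1/2}$. For $i\le n_0$ let $u_i=0$. For $i>n_0$ let $u_i=\pm\lceil g_n^2\rceil^{-1/2}\Gamma e_{j(i)}$, where $j(i)$ cycles through $1,\dots,d$. Write $B_i=\sum_{l\le i}u_lx_l^\top$, and choose the sign of $u_i$ so that $u_i^\top B_{i-1}V_i^{-1}x_i\le0$. This choice is predictable. The estimator is
\[
\tht=(A_n+B_n)^{-1}\sum_i(w_i+u_i)y_i .
\]
Since $V_i\succeq V_{i-1}$, $\|u_i\|^2\le1/g_n$ and $x_i^\top V_i^{-1}x_i\le\log(1+q_i)$, we have
\[
\|B_iV_i^{-1/2}\|_F^2\le\|B_{i-1}V_{i-1}^{-1/2}\|_F^2+g_n^{-1}\log(1+q_i)\qquad(i>n_0).
\]
Summing gives $B_nV_n^{-1/2}\pto0$, so the singular values of $(A_n+B_n)S_n^{-1/2}$ tend to one. Next,
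\[
(A_n+B_n)(\tht-\ts)=\Big[\sum_{i\le n_0}w_i\epsilon_i+\sum_{i>n_0}u_i\epsilon_i\Big]+\sum_{i>n_0}w_i\epsilon_i .
\]
On the event $\Lambda_{n_0}\preceq g_nI$, the outer products of the weights in the bracket sum to $g_nI$. Lemma~\ref{lem:clt}, with the weights truncated off this event as before, shows that the bracket divided by $\sqrt{g_n}$ converges to $\Nor(0,I)$. The last sum has total conditional variance at most $(L_n-L_{n_0})/4=o_p(g_n)$, so it is $o_p(\sqrt{g_n})$ by stopping and Chebyshev's inequality. Taking the polar factor of $(A_n+B_n)S_n^{-1/2}$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:pf2}

For fixed $\lambda$ and $\beta$, define
\[
\rho_i=(1+q_i)^{1/2-\beta},\qquad b_i=\sqrt{\tfrac{1+q_i}{q_i}}\,\big(1-(1+q_i)^{-\beta}\big),\qquad \tau=\frac{\beta^2}{2\beta-1}.
\]
Let $P_i=(I-k_ix_i^\top)\cdots(I-k_1x_1^\top)$ be the linear part of $m_i$, with $P_0=I$, and let $z_i=m_i(\ts)-\ts$. For a sequence of vectors $(v_i)_{i=0}^n$, introduce the seminorm
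\[
\tn{(v_i)}^2=\|v_n\|_{V_n}^2+\sum_{i=1}^n\frac{1-\rho_i^2}{q_i}\langle x_i,v_{i-1}\rangle^2 .
\]

\begin{lemma}\label{lem:rec}
\begin{enumerate}
\item For every $v\in\R^d$, $\tn{(P_iv)}^2=\lambda\|v\|^2$. Moreover, $\sum_ib_i^2\le\beta^2L_n$.
\item Let $M_n=\tn{(z_i)}^2-\sum_ib_i^2$. If $\beta>\frac12$, (A) holds and $L_n\le\bar L$ almost surely, then
\[
\E|M_n|\le\big(2(K+1)\bar L\big)^{2/(2+\Delta)}+2\sqrt{\tau\bar L}.
\]
\item If $\beta>\frac12$, the errors are sub-Gaussian as in Theorem~\ref{thm:upper}(b), and $\theta$ is fixed, then with probability at least $1-\alpha$, for all $n$,
\[
\|m_n(\theta)-\ts\|_{V_n}^2\le\lambda\|\theta-\ts\|^2+\beta^2L_n+2\tau\log(1/\alpha).
\]
\end{enumerate}
\end{lemma}
\noindent We first deduce the theorem, and prove the lemma at the end of this subsection.

By (a), $\|P_nv\|_{V_n}\le\sqrt\lambda\|v\|$. If $S_n\succ0$, this rules out $P_nv=v$ for $v\neq0$, so the fixed point exists and is unique. It satisfies $\tht_{\beta,\lambda}-\ts=P_n(\tht_{\beta,\lambda}-\ts)+z_n$.

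Let a superscript $(j)$ denote quantities computed at $\lambda=\eta^2e^{hj}$. Since $\eta^2e^{-h}\le\widehat\lambda/\lmin(S_n)\le\eta^2$, the triangle inequality and a comparison of eigenvalues give
\begin{equation}\label{eq:reduce}
(1-\eta)^2\|\tht_\beta-\ts\|_{S_n}^2\le\|z_n^{(\widehat\jmath)}\|^2_{V_n^{(\widehat\jmath)}},\qquad
L_n^{(\widehat\jmath)}\le\Phi(S_n)+d\log(1+e^h/\eta^2).
\end{equation}

\paragraph{Part (a).} We have $1\le\lmin(S_n)\le n/d$, so $0\le\widehat\jmath\le1/\eta$. For each $j$ in this range, $L_n^{(j)}\le d\log(1+e^N/\eta^2)\le CdN$. Also $\tau\le1/(2\eta)$ and $2/(2+\Delta)\le1-\Delta/3$. Summing Lemma~\ref{lem:rec}(b) over $j$ gives
\begin{equation}\label{eq:M}
\E|M_n^{(\widehat\jmath)}|\le\frac C\eta\Big\{(dN)^{1-\Delta/3}+\sqrt{dN/\eta}\Big\}\le CdN^{1-\Delta/6}.
\end{equation}
By \eqref{eq:reduce} and Lemma~\ref{lem:rec}(a),
\[
(1-\eta)^2\|\tht_\beta-\ts\|_{S_n}^2\le\beta^2\Phi(S_n)+d\big(\eta N+\log(2/\eta^2)\big)+|M_n^{(\widehat\jmath)}| .
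\]
Both claims follow because $(1-\eta)^{-2}\le1+6\eta$ and $\eta\,\Phi(S_n)\le dN^{1-\Delta/6}$.

\paragraph{Part (b).} For each $j\in\mathbb Z$, apply Lemma~\ref{lem:rec}(c) with $\theta=\ts$ at level $\frac13\alpha\eta(1+|j|)^{-1-\eta}$. These levels sum to at most $\alpha$. Now use \eqref{eq:reduce} and $1+|\widehat\jmath|\le2+|\log\lmin(S_n)|$. \qed

\subsubsection*{Proof of Lemma~\ref{lem:rec}}
Fix $z\in\R^d$ and $\epsilon\in\R$, and let $z'=z+k_i(\epsilon-\langle x_i,z\rangle)$. Write $z=z^\perp+sV_{i-1}^{-1}x_i/\sqrt{q_i}$ with $s=\langle x_i,z\rangle/\sqrt{q_i}$, so that $\langle x_i,z^\perp\rangle=0$. The two summands are orthogonal for both $V_{i-1}$ and $V_i$, and only the second is changed by the update. The vector $V_{i-1}^{-1}x_i/\sqrt{q_i}$ has squared norm $1$ for $V_{i-1}$ and $1+q_i$ for $V_i$. Hence
\begin{equation}\label{eq:energy}
\|z'\|_{V_i}^2=\|z\|_{V_{i-1}}^2-s^2+(\rho_is+b_i\epsilon)^2 .
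\end{equation}
With $\ell=\log(1+q_i)$, we have $b_i^2=(1-e^{-\beta\ell})^2/(1-e^{-\ell})\le1$. Applying Cauchy--Schwarz to $1-e^{-\beta\ell}=\beta\int_0^\ell e^{-t/2}e^{-(\beta-1/2)t}\,dt$ gives
\begin{equation}\label{eq:b}
b_i^2\le\beta^2\int_0^\ell e^{-(2\beta-1)t}\,dt,\qquad\text{so}\qquad b_i^2\le\beta^2\ell\quad\text{and}\quad b_i^2\le\tau(1-\rho_i^2).
\end{equation}
Summing \eqref{eq:energy} with $\epsilon=0$, and summing \eqref{eq:b}, proves (a).

For (b), put $s_i=\langle x_i,z_{i-1}\rangle/\sqrt{q_i}$. Summing \eqref{eq:energy} shows that
\[
M_n=\sum_ib_i^2(\epsilon_i^2-1)+2\sum_i\rho_ib_is_i\epsilon_i .
\]
All terms are integrable by induction, since $s_i^2\le\|z_{i-1}\|_{V_{i-1}}^2$. Thus $\E M_n=0$, which gives $\E\sum_i(1-\rho_i^2)s_i^2\le\bar L$. By \eqref{eq:b}, the second term of $M_n$ has second moment at most $4\tau\bar L$. For the first term we use the von Bahr--Esseen inequality \cite{vBE}: martingale differences satisfy $\E|\sum_iX_i|^p\le2\sum_i\E|X_i|^p$ for $1\le p\le2$. With $p=1+\Delta/2$ and $b_i\le1$, the $p$th moment of the first term is at most $2(K+1)\bar L$.

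For (c), let $\zeta\sim\Nor(0,1)$ be independent of the data and let $s$ be $\F_{i-1}$-measurable. Using $e^{x^2/2}=\E_\zeta e^{\zeta x}$, the sub-Gaussian bound and \eqref{eq:b},
\[
\E\Big[e^{(\rho_is+b_i\epsilon_i)^2/(2\tau)}\,\Big|\,\F_{i-1}\Big]\le\E_\zeta\exp\Big(\frac{\zeta\rho_is}{\sqrt\tau}+\frac{(1-\rho_i^2)\zeta^2}2\Big)=\rho_i^{-1}e^{s^2/(2\tau)} .
\]
Now $\prod_{i\le n}\rho_i=e^{-\beta^2L_n/(2\tau)}$. By \eqref{eq:energy}, the process $\exp\{(\|m_n(\theta)-\ts\|_{V_n}^2-\beta^2L_n)/(2\tau)\}$ is therefore a supermartingale, and Ville's inequality finishes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:pf3}

All the bounds come from designs in which $\ts_d$ is one of two distant values and the data do not reveal which. The following lemma is proved in Appendix~\ref{app:hard}.

\begin{lemma}\label{lem:hard}
Let $n/d\to\infty$ and $\kappa=\kappa_{n,d}$. There are standard algorithms, priors, statistics $\widetilde U$ and random signs $\xi\in\{\pm1\}$ such that, under the joint law,
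\begin{equation}\label{eq:hard}
\E\big|\E[\xi\mid\text{data}]\big|\to0,\qquad \frac{\ts_d-\widetilde U}{\se\sqrt\kappa}-\xi\pto0,\qquad \lmin(S_n)\|e_d\|_{S_n^{-1}}^2\pto1 .
\end{equation}
In the setting of Theorem~\ref{thm:lower}(d), the same holds with $\kappa=\frac14\sum_j(p_j-p_d)\log n$, and in addition $\log\lambda_j(S_n)/\log n\pto p_j$.
\end{lemma}

We count any independent randomization as part of the data. By the first limit in \eqref{eq:hard}, the expectation of a bounded function of $(\text{data},\xi)$ changes by $o(1)$ if $\xi$ is replaced by an independent fair sign. Given $\widehat U$, put $Y=(\widehat U-\widetilde U)/(\se\sqrt\kappa)$ and
\[
W=\frac{\widehat U-\ts_d}{\se\sqrt\kappa}=Y-\xi+o_p(1).
\]

\paragraph{Parts (a) and (d).} The function $\varphi(x)=\min(x^2,4)$ is bounded and Lipschitz, and $\varphi(y-1)+\varphi(y+1)\ge2$ for all $y$. Hence
\begin{equation}\label{eq:trunc}
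\E\min(W^2,4)\ge1-o(1).
\end{equation}
This bounds the Bayes risk, and therefore the maximum risk.

\paragraph{Part (b).} The rescaled interval $(\mathcal I-\widetilde U)/(\se\sqrt\kappa)$ comes within $\varepsilon/2$ of $\xi$ with probability at least $1-\alpha-o(1)$. The same is then true of $-\xi$. When both events occur, its length is at least $2-\varepsilon$.

\paragraph{Part (c).} A limit that holds along every sequence of parameters also holds under the prior. Since $e^{-\mathrm i\pi\xi/2}=-\mathrm i\xi$,
\[
\E e^{\mathrm i\pi W/2}=-\mathrm i\,\E\big[\xi e^{\mathrm i\pi Y/2}\big]+o(1)\to0 .
\]
Suppose that $\sqrt{\gamma_n\kappa}\,W\dto\Nor(0,1)$ and that $\gamma_n\kappa\ge c>0$ along a subsequence. Characteristic functions converge locally uniformly, so along that subsequence $\E e^{\mathrm i\pi W/2}=e^{-\pi^2/(8\gamma_n\kappa)}+o(1)$. This is a contradiction.

Next suppose that \eqref{eq:old} holds. We have $(\tht_d-\ts_d)/\se=\langle v,S_n^{1/2}(\tht-\ts)\rangle$ for the unit vector $v=S_n^{-1/2}e_d/\se$. Since $S_n^{-1/2}\succeq\sqrt{\lmin(S_n)}\,S_n^{-1}$, the third limit in \eqref{eq:hard} gives $\langle v,e_d\rangle\pto1$. So $v\pto e_d$, and Slutsky's theorem reduces this case to the previous one.

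Finally, suppose that the $\chi^2_d$ limit holds and that $\gamma_n\kappa\ge c$ along a subsequence. With $\widehat U=\tht_d$ we have $W^2\le\|\tht-\ts\|_{S_n}^2/\kappa$, so \eqref{eq:trunc} gives $1\le\E\min(\chi^2_d/c,4)\le d/c$.

Part (e) is proved along with the construction, in Appendix~\ref{app:hard}. \qed

\section{Discussion}

We have found the minimax constant for estimation and for confidence intervals in adaptive linear regression, and we have characterized the rates at which \eqref{eq:old} is possible. These are worst-case statements, and least squares remains preferable when the design is known to be stable.

Two constants are left undetermined. For fixed $d\ge2$, the best coefficient of $\log n$ in a rotated Gaussian pivot is only shown to lie between $\frac{d-1}{4d}$ and $\frac32$. We also do not know whether Theorem~\ref{thm:upper}(b), optimized over $\beta$, is sharp for designs in which $\Phi(S_n)$ is of order $\log\log n$.

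\appendix

\section{Proof of Proposition~\ref{prop:dimfree}}\label{app:dimfree}

The data locate $\ts$ near a known sphere, and a Gaussian law is a mixture of uniform laws on large spheres. We begin with the second fact.

\begin{lemma}\label{lem:sphere}
Let $d\ge4$ and let $\omega$ be uniform on the unit sphere. There is a random pair $(r_1,r_2)$, independent of $\omega$, with $r_1\ge\frac12\sqrt{d-3}$ and $\|r_1e_1+r_2\omega\|^2\sim\chi^2_d$.
\end{lemma}
\begin{proof}
Put $u=d-3$ and $k=(d-1)/2$. A point mass at $x\ge u$ is obtained from $(r_1,r_2)=(\sqrt x,0)$. For $0\le\ell<u$, take $r_1=\frac12(\sqrt u+\sqrt\ell)$ and $r_2=\frac12(\sqrt u-\sqrt\ell)$. Since $\omega_1$ has density proportional to $(1-t^2)^{k-1}$, the squared norm then has density proportional to $((x-\ell)(u-x))^{k-1}$ on $[\ell,u]$. It suffices to write the $\chi^2_d$ density on $[0,u)$ as a positive mixture of these densities. Now
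\[
e^{-x/2}(1-x/u)^{-u/2}=\exp\Big(\frac u2\sum_{j\ge2}\frac{(x/u)^j}j\Big)=\sum_{j\ge0}c_jx^j\quad\text{with }c_j\ge0 .
\]
As $k-1=u/2$, the beta integral gives the required mixture:
\[
x^{d/2-1}e^{-x/2}=(1-x/u)^{k-1}\int_0^x(x-\ell)^{k-1}\sum_{j\ge0}\frac{c_j\,\ell^{j-1/2}}{\mathrm B(j+\frac12,k)}\,d\ell .\qedhere
\]
\end{proof}

\paragraph{Locating the sphere.} Use the tuning of Theorem~\ref{thm:upper}(a), with $\beta=\frac12+\eta$ and $\lambda=\widehat\lambda$. The function $F(\theta)=\tn{(m_i(\theta)-\theta)}^2$ is an observable quadratic. By \eqref{eq:M}, $F(\ts)=\sum_ib_i^2+o_p(N)$.

The quadratic part of $F$ is $v\mapsto\tn{(P_iv-v)}^2$. Lemma~\ref{lem:rec}(a) gives $\tn{(P_iv)}\le\eta\|v\|_{S_n}$. Since $1-\rho_i^2\le2\eta q_i$, the constant sequence $v$ has seminorm between $\|v\|_{S_n}$ and $(1+\eta)\|v\|_{S_n}$. So the quadratic part equals $(1+O(\eta))\|v\|_{S_n}^2$. If $\bar\theta$ minimizes $F$, it follows that
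\[
\|\ts-\bar\theta\|_{S_n}^2=\widehat r^{\,2}+o_p(N),\qquad \widehat r^{\,2}=\Big(\sum_ib_i^2-F(\bar\theta)\Big)_+ .
\]
By \eqref{eq:reduce}, $\widehat r^{\,2}$ is at most a non-random quantity asymptotic to $\frac{d-1}4\log n$. We may therefore choose $g_n\sim\frac{d-1}{d-3}\log n$ with $\widehat r^{\,2}/g_n\le(d-3)/4$.

\paragraph{Enlarging the sphere.} Let $v$ be a top unit eigenvector of $S_n$. Then
\[
\langle v,S_n^{1/2}(\tht_{\rm LS}-\ts)\rangle^2\le\sum_{j=1}^d\frac{(\sum_ix_{ij}\epsilon_i)^2}{(S_n)_{jj}}=o_p(N).
\]
The last step holds because each summand is the loss of least squares in a standard one-dimensional design, to which Theorem~\ref{thm:upper}(a) applies with $\Phi=0$. Put
\[
\zeta=g_n^{-1/2}S_n^{1/2}(\ts-\bar\theta),\qquad \widehat a=g_n^{-1/2}\langle v,S_n^{1/2}(\tht_{\rm LS}-\bar\theta)\rangle .
\]
Then $\|\zeta\|^2=\widehat r^{\,2}/g_n+o_p(1)$ and $\langle v,\zeta\rangle=\widehat a+o_p(1)$. Draw $(r_1,r_2,\omega)$ as in Lemma~\ref{lem:sphere}, independently of the data, and let
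\[
t=\widehat a+\big(\widehat a^2+r_1^2-\widehat r^{\,2}/g_n\big)^{1/2},\qquad \tht=\bar\theta+\sqrt{g_n}\,S_n^{-1/2}(tv+r_2\omega).
\]
We have $t=O_p(1)$ and $\|tv-\zeta\|^2=r_1^2+o_p(1)$. Moreover, $g_n^{-1/2}S_n^{1/2}(\tht-\ts)=(tv-\zeta)+r_2\omega$. By rotation invariance of $\omega$, the squared norm of this vector converges in law to $\chi^2_d$. An independent Haar-distributed $O_n$ then gives \eqref{eq:new}. \qed

\section{Proof of Lemma~\ref{lem:clt}}\label{app:clt}

Let $G(a,H)=\E f(a+H^{1/2}Z)$, $H_i=I-\sum_{j\le i}v_jv_j^\top$ and $a_i=\sum_{j\le i}v_j\epsilon_j$. Then $\E f(T)-\E f(Z)=\sum_i\E[G(a_i,H_i)-G(a_{i-1},H_{i-1})]$. With $\zeta$ an independent standard normal variable, the $i$th term equals
\[
\E\big[G(a_{i-1}+v_i\epsilon_i,H_i)-G(a_{i-1}+v_i\zeta,H_i)\big].
\]
Here $a_{i-1}$, $v_i$ and $H_i$ are $\F_{i-1}$-measurable, so the term vanishes for Gaussian errors. In general, expand to second order in $\epsilon_i$ and in $\zeta$. The polynomial parts cancel. The remainder at $t$ is at most $\min(\|tv_i\|^2,\|tv_i\|^3)\le\|tv_i\|^{2+\Delta}$. We conclude using $\E|\zeta|^{2+\Delta}\le2$ and $\sum_i\|v_i\|^2\le d$. \qed

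\section{Proofs of Lemma~\ref{lem:hard} and Theorem~\ref{thm:lower}(e)}\label{app:hard}

Symbols introduced in this appendix are local to it. By passing to subsequences, we may treat $d\ge2$ and $d=1$ separately.

\subsection{The case $d\ge2$}

\paragraph{The prior.} Let $m=\lfloor n/d\rfloor-1$, which tends to infinity. Split the first $d-1$ coordinates into \emph{singles} and \emph{pairs}, keeping the number of singles bounded. Choose $\lambda\ge1$, and give each block a number $\ell$ with
\[
\sqrt{\log m}\le\ell\le\log m,\qquad \lambda\ell e^\ell\le m/4 .
\]
Let $D$ be the sum of $\ell$ over the $d-1$ coordinates, and put $\delta^2=\sqrt{dD}/\lambda$. Note that $D/d\to\infty$ and $D/d\le\log m$.

Draw $H$ uniformly from $\{0,1\}$ and set $\ts_d=H\delta$. If $H=1$, the first coordinate of each block is $\Nor(0,1/\lambda)$. If $H=0$, the second coordinate of each pair is $\Nor(0,1/\lambda)$. These draws are independent, and all other coordinates are zero. Let $\P_0$ and $\P_1$ be the two conditional laws of the data.

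\paragraph{The design.} The blocks are sampled in turn, for $m$ rounds each. Within a block, put $q=\ell/m$ and $b_t^2=\lambda q(1+q)^{t-1}$ for $t=1,\dots,m$. Then $\lambda+\sum_{s\le t}b_s^2=\lambda(1+q)^t$. The covariate is $x_i=(u_i,a_i)$, where $u_i\in\R^{d-1}$ is supported on the current block and equals $b_t$ for a single and $(b_t,(-1)^tb_t)$ for a pair. Let $\mu_i^H$ be the posterior mean of the first $d-1$ coordinates given $H$ and $i$ observations. The last coordinate is
\[
a_i=\langle u_i,\mu^0_{i-1}-\mu^1_{i-1}\rangle/\delta .
\]

\paragraph{Indistinguishability.} With this choice, the predictive mean of $y_i$ is $\langle u_i,\mu^0_{i-1}\rangle$ under both hypotheses. Let $\nu_i$ be $y_i$ minus this mean. The data are the same function of $\nu$ under both hypotheses. By Gaussian conjugacy, the $\nu_i$ are independent $\Nor(0,1+q)$, except that singles have variance $1$ under $\P_0$.

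Pairs therefore contribute nothing to the Kullback--Leibler divergence of $\P_0$ from $\P_1$, and each single contributes at most $mq^2/4\to0$. So the total variation distance tends to zero. This is the first limit in \eqref{eq:hard}, with $\xi=2H-1$. It also allows us to prove all remaining statements about the data under $\P_1$ alone.

\paragraph{The Gram matrix.} In round $t$ of a block, the first coordinate of $\mu^1$ increases by $b_t\nu_t/(\lambda(1+q)^t)$. In a pair, the second coordinate of $\mu^0$ increases by $(-1)^t$ times that amount. Extend each block's innovations to all $t>m$ by independent copies, and let $\psi$ be the resulting limit of $\mu^0-\mu^1$. Summing a geometric series gives $\E\|\psi\|^2=(d-1)/\lambda$.

Let $X$ have rows $u_i^\top$, and write $\delta a=X\psi+r$. Within a block,
\begin{equation}\label{eq:r}
r_t=\frac q{1+q}\sum_{k\ge0}(1+q)^{-k/2}\big(1-(-1)^k\mathbf 1_{\rm pair}\big)\nu_{t+k}.
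\end{equation}
Thus $r$ is a centered Gaussian vector with independent blocks. The variance of $r_t$ is $q$ in a single and $4q/(2+q)$ in a pair, so $\E\|r\|^2=(1+o(1))D$. Bounding the filter in \eqref{eq:r} by its $\ell_1$ norm gives
\[
\|\operatorname{Cov}(r)\|_{\rm op}\le\max 4\big(1+\sqrt{1+q}\big)^2\le24 .
\]
Hence $\operatorname{Var}\|r\|^2\le48\,\E\|r\|^2$. If $\Pi$ is the projection onto the columns of $X$, we also have $\E\|\Pi r\|^2\le24d=o(D)$. The Schur complement $J=1/(S_n^{-1})_{dd}=\|(I-\Pi)a\|^2$ therefore satisfies
\begin{equation}\label{eq:J}
\delta^2J=\|(I-\Pi)r\|^2=(1+o_p(1))D .
\end{equation}
With $\widetilde U=\delta/2$, this is the second limit in \eqref{eq:hard} for any $\kappa\sim D/4$.

The matrix $G=X^\top X$ is block diagonal. Its diagonal entries are $(1+o(1))\lambda e^\ell$, and the off-diagonal entry of a pair is at most $b_m^2\le\lambda qe^\ell$ in absolute value. The vector $c=G^{-1}X^\top a$ satisfies $\delta c=\psi+G^{-1}X^\top r$, so
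\[
\E\|c\|^2\le\frac{2}{\delta^2}\Big(\frac d\lambda+24\operatorname{tr}G^{-1}\Big)=O\big(\sqrt{d/D}\big)\to0 .
\]
Now
\[
S_n=\begin{pmatrix}I&0\\c^\top&1\end{pmatrix}\begin{pmatrix}G&0\\0&J\end{pmatrix}\begin{pmatrix}I&c\\0&1\end{pmatrix}.
\]
Up to factors $1+o_p(1)$, the eigenvalues of $S_n$ are thus the numbers $\lambda e^\ell$ and $J=(1+o_p(1))\lambda\sqrt{D/d}$. Since $\sqrt{D/d}\le\sqrt{\log m}=o(e^\ell)$, the smallest is $J$. This gives the third limit in \eqref{eq:hard}, and also $\P(S_n\succeq I)\to1$.

\paragraph{Making the design standard.} We have $\|u_i\|^2\le\frac12$. By Doob's inequality, $\E\max_ia_i^2\le2\E\|\psi\|^2/\delta^2\to0$. So with probability tending to one, all covariates lie in the unit ball.

Modify the algorithm to play zero from the first round in which this would fail. At least $d$ rounds remain after the blocks. Use them to play $e_1,\dots,e_d$ if the Gram matrix does not yet dominate $I$, and play zero in all other rounds. The modified algorithm is standard. It agrees with the original with probability tending to one, so \eqref{eq:hard} persists.

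\paragraph{Choice of parameters.} For the first claim of the lemma, use at most one single, and take $\lambda=1$ and $\ell=\log m-2\log\log m$. Then $D\sim(d-1)N$. For the second claim, use only singles, and take
\[
\lambda=n^{p_d},\qquad \ell_j=\max\big\{(p_j-p_d)\log n-2\log\log n,\ \sqrt{\log m}\big\}.
\]
In both cases the constraints hold for large $m$, and $D\sim4\kappa$. The description of the eigenvalues above gives $\log\lambda_j(S_n)/\log n\pto p_j$ in the second case.

\paragraph{Proof of Theorem~\ref{thm:lower}(e).} Use only singles, with $p_1=\dots=p_{d-1}=1$ and $p_d=0$. Then $\mu^0\equiv0$, so $y=\nu$, and $\P_0$ is the law of the data under $\ts=0$. The partitioned regression formula gives
\[
\tht_{{\rm LS},d}/\delta=\langle\nu,(I-\Pi)r\rangle/\|(I-\Pi)r\|^2 .
\]
Under $\P_1$, formula \eqref{eq:r} shows that the Gaussian quadratic form $\langle\nu,r\rangle$ has mean $D$ and variance at most $4\E\|r\|^2=O(D)$. Also $\langle\Pi\nu,\Pi r\rangle=O_p(1)$. So $\tht_{{\rm LS},d}/\delta\pto1$ under $\P_1$, and hence under $\P_0$. By \eqref{eq:J}, $J(\tht_{{\rm LS},d})^2=(1+o_p(1))D$, and $D\sim4\kappa_{n,d}$. \qed

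\subsection{The case $d=1$}

Let $B=\lceil\log n\rceil$, $\bar k=\lfloor\log n/(2\log B)\rfloor$ and $c^2=2\log\bar k-4\log\log\bar k$. Then $c^2\sim\kappa_{n,1}$. With independent fair signs $\xi_k$, put
\[
\ts=c\sum_{k=1}^{\bar k}\xi_kB^{-k},\qquad \theta^{(k)}=c\sum_{j<k}\xi_jB^{-j}.
\]
Then $|B^k(\ts-\theta^{(k)})-c\xi_k|\le c/(B-1)$. The possible values of $\theta^{(k)}$ form a set $\mathcal C_k$ whose points are at least $cB^{1-k}$ apart.

The algorithm plays $x_i=1$ and computes the sample mean $\bar y_k$ after $B^{2k}$ rounds, for $k=1,\dots,\bar k$. It \emph{triggers} at the first stage $T$ at which $\bar y_T$ is within $c^{-2}B^{-T}$ of a point $\widetilde U\in\mathcal C_T$, and plays zero from then on. If it never triggers, it stops at $T=\bar k$ with $\widetilde U=0$. The design is standard, with $S_n=B^{2T}$. Let $\xi=\xi_T$, and let $\mathcal E$ be the event that the algorithm triggers and $\widetilde U=\theta^{(T)}$.

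\paragraph{The event $\mathcal E$ is likely.} Let $W_k=B^{-k}\sum_{i\le B^{2k}}\epsilon_i$. These variables are standard normal, and $W_k=W_{k-1}/B+\sqrt{1-B^{-2}}\,\zeta_k$ with $\zeta_k$ standard normal and independent of the past. With probability tending to one, $\max_{0\le k\le\bar k}|W_k|\le2c$. On that event $|\bar y_k-\theta^{(k)}|\le4cB^{-k}$, so no other point of $\mathcal C_k$ can cause a trigger.

Condition on $\ts$ and on a past with $|W_{k-1}|\le2c$. We have $|\bar y_k-\theta^{(k)}|\le c^{-2}B^{-k}$ when $\zeta_k$ falls in a certain interval of length at least $2c^{-2}$, on which $|\zeta_k|\le c+O(c^{-2})$. For large $n$, this has probability at least
\[
\tfrac12c^{-2}e^{-c^2/2}\ge\frac{\log\bar k}{4\bar k}.
\]
The probability of no trigger is therefore at most $\bar k^{-1/4}+o(1)$, and $\P(\mathcal E)\to1$. On $\mathcal E$ we have $(\ts-\widetilde U)/\se=c\xi+O(c/B)$, which gives the second limit in \eqref{eq:hard}. The third limit is trivial.

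\paragraph{The sign is hidden.} Fix data on which the algorithm triggers. The posterior is proportional to the prior times $\exp(-B^{2T}(\theta-\bar y_T)^2/2)$. On the set where $\theta^{(T)}=\widetilde U$, the reflection $\theta\mapsto2\widetilde U-\theta$ preserves the prior and flips $\xi$. It changes the log-likelihood by at most
\[
2B^{2T}|\theta-\widetilde U|\,|\bar y_T-\widetilde U|\le4/c .
\]
Hence $\E|\E[\xi\mid\text{data}]|\le e^{4/c}-1+\P(\mathcal E^c)\to0$. \qed

\end{document}
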